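\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Pk}{\mathcal P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathbb Z}

\title{Genericity of tangles in prime knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a two-string tangle without local knots. We prove that all but an exponentially small proportion of the prime knots with at most $n$ crossings contain linearly many disjoint copies of $P$. This proves the conjecture of Belousov and Malyutin that, for every nontrivial knot $J$, almost every prime knot is a satellite of $J$. It also shows that the genus, unknotting number, bridge number and simplicial volume of a generic prime knot grow linearly in $n$.
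\end{abstract}

\maketitle

\section{Introduction}

Let $\Pk(n)$ be the set of prime knots with crossing number at most $n$, where knots are unoriented and taken up to homeomorphism of $S^3$. One aim of knot tabulation is to learn what a typical member of $\Pk(n)$ looks like. Nearly all knots in the tables, which now reach $20$ crossings \cite{Th}, are hyperbolic, and this was conjectured to persist \cite[p.~119]{Ad}. Malyutin \cite{Mal} showed that the conjecture is incompatible with the additivity of crossing number, and Belousov and Malyutin \cite{BM} then disproved it. They showed that the proportion of satellites of any given nontrivial knot has positive upper limit, and they conjectured that it tends to $1$.

In other models of random knots, such questions are answered by a \emph{pattern theorem} in the sense of Kesten \cite{Ke}: every admissible local configuration occurs linearly often, outside an exponentially small set. This approach applies to lattice polygons \cite{SSW} and to knot diagrams \cite{Ch1}. For knot \emph{types}, Chapman \cite{Ch2} obtained a pattern theorem in the alternating case, where the flyping theorem describes all minimal diagrams. No such description is available in general.

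We prove a pattern theorem for all prime knots. A \emph{tangle} is a ball with two disjoint properly embedded arcs. A \emph{copy} of a tangle $P$ in a knot $K$ is a ball $B\subset S^3$ with $(B,B\cap K)$ homeomorphic to $P$.

\begin{thm}\label{thm:main}
Every tangle $P$ satisfies one of the following.
\begin{enumerate}
\item If $P$ has no local knot, then there is $c>0$ such that
\[
\lim_{n\to\infty}\frac{\#\{K\in\Pk(n): K\text{ contains at least $cn$ disjoint copies of }P\}}{\#\Pk(n)}=1,
\]
and the error is exponentially small in $n$.
\item If $P$ has a local knot, then at most one prime knot contains $P$.
\end{enumerate}
\end{thm}

\begin{cor}[The Belousov--Malyutin conjecture]\label{cor:BM}
For every nontrivial knot $J$, the proportion of satellites of $J$ in $\Pk(n)$ tends to $1$ exponentially fast. Moreover, a generic knot in $\Pk(n)$ has linearly many disjoint companions of type $J$.
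\end{cor}

Item (2) is immediate, since a local knot is a connected summand. For item (1) we use the counting scheme of Chawla, Choi and Tiozzo \cite[Section 3]{CCT}. To show that group elements avoiding a given segment are rare, they insert the segment at $m$ of linearly many places and recover the places from the result. The binomial number of choices then outweighs the cost $e^{O(m)}$. Ding and Yang \cite{DY} have developed such insertions for acylindrically hyperbolic groups.

For knots, the difficulty is that different places in a minimal diagram might be isotopic. We do not rule this out. Instead we show that a knot with few distinguishable places has a short description, so that there are few such knots. A second difficulty is that a satellite knot can have a huge symmetry group, which identifies further places. We remove most symmetries by marking a sparse system of separating curves. Those that remain are supported in small companions, which we arrange to delete without losing much information. As in \cite{BM}, primeness is preserved by working at places where two meridians do not commute.

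\subsection*{Linear growth of invariants}
In Section \ref{sec:inv} we apply Theorem \ref{thm:main} to classical invariants. Each of those below is at most linear in the crossing number, and we show that this order is attained generically.

\begin{thm}\label{thm:inv}
There is $c>0$ such that, for all but an exponentially small proportion of $K\in\Pk(n)$, the Seifert genus, unknotting number, tunnel number, bridge number, braid index and simplicial volume of $K$ all lie between $cn$ and $n/c$.
\end{thm}

\subsection*{A remark on the counting model}
As in \cite{BM}, we count knots with \emph{at most} $n$ crossings. We make no claim about knots with exactly $n$ crossings. The constants given by the proof are very small, and we do not estimate them.

\section{Preliminaries}

We write $c(K)$ for the crossing number of $K$, $E(K)$ for its exterior and $G$ for its group. The letter $C$ denotes constants that depend only on $P$ and may change from line to line. They never depend on the auxiliary parameters introduced later.

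\subsection{Companions}
A \emph{companion} of $K$ is a submanifold $Y\subset E(K)$, up to isotopy, which is the exterior of a nontrivial knot and has incompressible boundary. We allow $Y=E(K)$, and we use the same name for $Y$ and its knot type. For prime $K$, the JSJ decomposition gives the following picture \cite{JS,Bu,Sch}.

\begin{enumerate}[label=(C\arabic*)]
\item The prime companions form a rooted tree under inclusion. By Kneser--Haken finiteness it has at most $Cc(K)$ vertices. The \emph{top piece} of a prime companion $Y$, that is, its JSJ piece along $\partial Y$, is hyperbolic, a cable space or a torus knot exterior. In particular, every incompressible torus in it is boundary-parallel. The other boundary tori of this piece bound companions, which we call the \emph{positions below} $Y$. Each position is a connected sum of children of $Y$, its \emph{summands}, which share its meridian. Every composite companion is a sum of summands of one position.
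\item Let $Z$ be a position with meridian $m$. Let $V$ be its composing space, or a collar of $\partial Z$ if $Z$ is prime. Then $V$ is the product of a planar surface and a circle representing $m$, and the centralizer of $m$ is $\pi_1V$. Hence meridians of different positions are not conjugate.
\item Adding summands to a position, or deleting some but not all of them, leaves the other JSJ pieces unchanged. Deleting summands replaces $G$ by its quotient by the normal closure of their commutator subgroups.
\item The \emph{wrapping number} of $Y$ is the least number of points in which $K$ meets a meridian disc of the solid torus $S^3\setminus Y$. Wrapping numbers are multiplicative, so they at least double from a prime companion to a child.
\end{enumerate}

A prime knot is \emph{non-cable} if the top piece of $E(K)$ is hyperbolic. Its peripheral subgroup is then malnormal \cite{HW}. Consequently, \emph{two distinct conjugates of the oriented meridian have trivial common centralizer}.

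We also use three theorems on knot groups. They are residually finite, hence Hopfian \cite{He}. A prime knot is determined by its group \cite{Wh,GL}. A knot group surjects onto only finitely many knot groups \cite{AL}.

\begin{lem}\label{lem:kill}
Let $Z$ be a position of a prime knot $K$, with meridian $m$, and let $J$ be a knot. Suppose that a homomorphism $\pi_1E(J)\to G$ sends a meridian to $m$ and has noncyclic image. Then $\pi_1E(J)$ surjects onto the group of a summand of $Z$.
\end{lem}

\begin{proof}
Let $H$ be the image, $X$ the corresponding cover of $E(K)$, and $N$ an irreducible compact core of $X$. The group $H_1(H)$ is generated by $m$, and
\[
1-b_1(N)+b_2(N)=\chi(N)=\chi(\partial N)/2\le0 .
\]
So $H_1(X)=\Z$, $H_2(X)=0$, and $\partial N$ is a torus. This torus is incompressible because $H$ is not cyclic.

Take $V$ as in (C2), and let $\widetilde V=\Sigma\times S^1$ be the component of its preimage with group $H\cap\pi_1V$. We claim that $\pi_1\Sigma\neq1$. Otherwise $\partial\widetilde V$ contains an open annulus with group $\langle m\rangle$, which separates $X$ because $m$ generates $H_1(X)$. Apply the relative core theorem \cite{Mc} on both sides of this annulus. We obtain a core in whose boundary $m$ lies. Then $m$ belongs to a subgroup $\Z^2<H$, which lies in $\pi_1V$ by (C2). This is a contradiction.

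Since $H_2(X)=0$, every torus in the interior of $X$ bounds a compact submanifold. In particular $\Sigma$ is planar. Take a vertical torus over an essential curve in the interior of $\Sigma$. Its compact side meets $\Sigma$ in a compact planar surface other than a disc. Hence some boundary torus $T$ of $\widetilde V$ bounds a compact $W$ on the side away from $\widetilde V$.

The manifold $W$ contains no cover of $E(K)\setminus Z$, since it misses $\partial X$. It therefore contains no cover of $V$ either. So $W$ is a finite cover of a summand $Z_i$, with connected boundary to which the meridian lifts. Such a cover extends to an unbranched cover of $S^3$, so $W\cong Z_i$.

Let $X'$ be the closure of $X\setminus W$. Since $H_2(X)=0$ and $H_1(W)\to H_1(X)$ is an isomorphism, the Mayer--Vietoris sequence shows that $H_1(T)\to H_1(X')$ is an isomorphism. Thus $\pi_1X'$ retracts onto $\pi_1T$, and $H$ retracts onto $\pi_1W$.
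\end{proof}

\begin{lem}\label{lem:outer}
Let $X\subset S^3$ be a compact irreducible $3$-manifold with connected nonempty boundary. There are disjoint nontrivial knot exteriors $Y_1,\dots,Y_t\subset X$ with incompressible boundaries, unique up to isotopy, such that every incompressible torus in $X$ is isotopic into one of them. Up to isotopy, $X$ contains only finitely many exteriors of prime knots with incompressible boundary.
\end{lem}

\begin{proof}
An incompressible torus bounds a nontrivial knot exterior on the side away from $\partial X$. Such tori can be isotoped off compressing discs, so we may assume that $\partial X$ is incompressible. They are then isotopic into Seifert components of the characteristic submanifold \cite{JS}.

Discard the components that are solid tori. Since tori separate and $\partial X$ is connected, each remaining component has exactly one boundary torus facing $\partial X$. Push these tori inward and keep the outermost ones. They bound the required family, and the stated property determines it up to isotopy. The last claim follows from the JSJ decompositions of the $Y_i$.
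\end{proof}

\subsection{Tangles}
We regard a $3$-manifold with a $1$-submanifold as an orbifold with cone angle $\pi$. It is \emph{irreducible} if every sphere with $0$ or $2$ marked points bounds a ball containing, respectively, no arc or one unknotted arc. A tangle is \emph{prime} if it is irreducible with incompressible boundary. A tangle without local knots is either prime or trivial, and a sum of prime tangles is prime \cite{Li}. Gluing irreducible orbifolds along incompressible boundary components gives an irreducible orbifold in which these surfaces stay incompressible.

An irreducible orbifold of this kind has a \emph{characteristic splitting} along incompressible tori and four-punctured spheres. It is the minimal splitting into atoroidal or Seifert fibred pieces, and it is unique up to isotopy. Every family of disjoint finite-volume hyperbolic suborbifolds with incompressible boundary is isotopic to a family of pieces \cite{BS,BMP}.

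For a nontrivial knot $J$, let $T(J)$ consist of two parallel copies of a $J$-knotted arc. It is prime, since its double branched cover is the exterior of a composite knot. If a closed curve runs through the knotted tube of $T(J)$ twice in the same direction, then it is a satellite of $J$ with winding number $2$.

From now on $P$ is prime. We enlarge it to a tangle that can be recognized inside any prime knot. Let $T$ be $T(J)$ for the trefoil, and form the horizontal sum
\[
Q_0=T+P+T+T .
\]
Position the third term so that its strings join top to bottom, and the other terms so that their strings join left to right. Position the first and last terms so that each string of $Q_0$ runs through one of their tubes twice in the same direction.

The two-bridge link $b(10,3)$ is hyperbolic and strongly invertible, with linking number $\pm3$. The quotient of its exterior by a strong inversion is a hyperbolic orbifold $S^2\times I$ with four arcs, which we call the \emph{shell}. All four arcs join the two boundary spheres. Indeed, otherwise an arc of the axis would divide one link component into two cycles that link the other component equally, and the linking number would be even.

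Let $Q$ be the prime tangle obtained by gluing the shell around $Q_0$. It contains $P$, and \emph{every closed curve that runs through a string of $Q$ is knotted}. Let $q(K)$ be the largest number of disjoint copies of $Q$ in $K$. Each copy contains its own trefoil companion, so $q(K)\le Cc(K)$. A homeomorphism of $Q$ preserves the shell up to isotopy. By Mostow--Prasad rigidity, such homeomorphisms induce only finitely many mapping classes on $\partial Q$.

\begin{lem}\label{lem:canon}
Let $K$ be prime with $q(K)\ge3$. Then $K$ is non-cable. Moreover, there is a family $\mathcal B(K)$ of $q(K)$ disjoint copies of $Q$, each a union of characteristic pieces, such that every family of two or more disjoint copies is isotopic to a subfamily of $\mathcal B(K)$.
\end{lem}

\begin{proof}
Let $B$ and $B'$ be disjoint copies, and suppose that $\partial B$ compresses. Then the tangle outside $B$ is split by a disc. It has no local knot, because $K$ is prime and every knot containing $Q$ is nontrivial. So it is trivial and its exterior is a handlebody. But this exterior contains the incompressible trefoil tori of $B'$, a contradiction.

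Thus the shells in any family of two or more copies are isotopic to characteristic pieces. Each copy then corresponds to a half-tree in the tree of pieces, and all these half-trees have the same number of vertices. Two of them cannot be properly nested. They cannot cover the tree either, since $q(K)\ge3$. So they are equal or disjoint, which gives $\mathcal B(K)$.

If $K$ were a cable or torus knot, its whole singular locus would lie in a Seifert fibred piece. This is impossible, since the shells meet $K$.
\end{proof}

\subsection{Diagrams}
We use the following form of the separator theorem of Lipton and Tarjan \cite{LT}. A planar graph with $n$ vertices and degrees at most $8$ can be cut into components with at most $s$ vertices by removing at most $Cn/\sqrt s$ edges.

A \emph{division} of a knot diagram $D\subset S^2$ is a choice of \emph{cut edges}. Take a regular neighbourhood of each component of the remaining graph, and cap off the boundary circles that miss $D$. The remaining boundary circles are the \emph{frame circles}. They meet each cut edge twice, and they are the equators of disjoint spheres in $S^3$.

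The region between these spheres that lies over one of the neighbourhoods is a \emph{cell}, and its \emph{size} is its number of crossings. In the other regions, and in cells of size one, the exterior of $K$ is a handlebody. A companion is \emph{local} if it is isotopic into a cell. This cell is unique, since disjoint companions are not isotopic.

There are finitely many cells of size at most $s$. By Lemma \ref{lem:outer}, each contains finitely many prime companions up to isotopy. Each of these has a meridian disc inside the cell. Hence \emph{the prime companions in cells of size at most $s$ have finitely many knot types and bounded wrapping numbers, and their meridians are words of bounded length in the Wirtinger generators of the cell}.

We also attach to $D$ a cell decomposition $\Theta$ of $S^2$. Its vertices are the midpoints of the edges of $D$. Join two midpoints across each corner of each face of $D$. This gives a square around each crossing and a polygon inside each face. Triangulate the polygons with more than three sides in a zigzag. If $D$ has $n$ crossings, then $\Theta$ has $2n$ vertices, degrees at most $8$, and faces with at most four sides. Each vertex $p$ carries a Wirtinger generator $x_p$, and the Wirtinger relations are carried by the crossing squares.

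\section{Insertions}

\begin{definition}
A \emph{loop} on an oriented knot $K$ is an oriented unknotted circle that meets $K$ in a finite nonempty set of \emph{vertices}, one of which is designated as the first. Each vertex has a parametrized ball in which the loop and $K$ are the two horizontal axes, with $K$ positively oriented.

Push the loop upward in these balls. The meridians of $K$ at the vertices, based along the resulting curve, form the \emph{tuple} of the loop. It is well defined up to simultaneous conjugation in $G$. The loop is \emph{nonabelian} if its tuple generates a nonabelian group.

A \emph{marking} $S$ is a family of disjoint loops, each given one of two colours, with at least three vertices in total. It is \emph{admissible} if every sphere that meets $K$ in two points and misses the loops bounds a ball that meets $K$ in an unknotted arc and contains no loop. The \emph{cost} of $S$, relative to a diagram of $K$, is the number of vertices and crossings added when $S$ is drawn with flat vertices. We let $\Gamma_S$ be the group of homeomorphisms of $(S^3,K)$ that preserve $S$ and are the identity on its vertex balls.
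\end{definition}

On a prime knot, a marking by nonabelian loops is admissible, and adding nonabelian loops preserves admissibility.

Take a subtree of $\Theta$ with $\ell$ vertices and select some of them. Lift the boundary of a neighbourhood of the tree above the diagram, and lower it to $K$ near the selected vertices. This gives a loop of cost $O(\ell)$ whose tuple consists of the selected Wirtinger generators.

\begin{lem}\label{lem:encode}
Let $S$ be an admissible marking of $K$ with $v$ vertices, of cost $a$ relative to a diagram with $n$ crossings. One can associate to it a prime non-cable knot $K^S$ with
\[
c(K^S)\le n+Ca,\qquad q(K^S)\le q(K)+v .
\]
A given knot $K'$ arises from at most $C^v\binom{q(K')}{v}$ homeomorphism types of marked knots with $v$ vertices.
\end{lem}

\begin{proof}
Remove the vertex balls from $(S^3,K\cup S)$. We claim that the resulting orbifold is irreducible with incompressible boundary.

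The graph $K\cup S$ is connected, so a sphere that misses it bounds an empty ball. If a sphere meets it twice, then by parity both points lie on $K$ or both lie on one loop. In the first case we use admissibility. In the second, all vertices lie on the same side as $K$. The other side contains only an arc of the loop, and this arc is unknotted because the loop is. Finally, compressing a vertex sphere would give two spheres that meet the graph twice. Their sides away from that vertex would contain no vertices, which forces $v=1$. This proves the claim.

Fix three positions of $Q$ that realize the three pairings of its endpoints. Glue one of them into each vertex ball, following an Eulerian circuit of the graph. The result is a knot $K^S$, which is prime by the claim. By Lemma \ref{lem:canon} it is non-cable, and we may take the vertex balls to belong to $\mathcal B(K^S)$.

Any other member of $\mathcal B(K^S)$ is a copy of $Q$ in the graph. Its strings cannot lie on loops, which are unknotted, so it is a copy of $Q$ in $K$. This bounds $q(K^S)$.

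To recover the marked knot, choose the $v$ vertex balls in $\mathcal B(K^S)$. For each one, choose its boundary parametrization, its colour, the direction of the loop, and whether it is a first vertex. There are at most $C$ choices for each ball.
\end{proof}

\begin{lem}\label{lem:rate}
The limit $\lambda=\lim_n(\#\Pk(n))^{1/n}$ exists, and $2\le\lambda<\infty$.
\end{lem}

\begin{proof}
Let $K_1\in\Pk(n_1)$ and $K_2\in\Pk(n_2)$. A minimal diagram of each has a crossing whose Wirtinger generators do not commute, since otherwise its group would be cyclic. Form $K=K_1\#K_2$ using a short band next to these crossings. Choose a loop of bounded cost that has an edge $e$ across the band and, for each $i$, has vertices at two noncommuting generators of $K_i$. Then $K\cup e$ contains both $K_1$ and $K_2$ as cycles.

Consider a sphere that meets $K$ twice and misses the loop. On the side away from the loop it cuts off an arc of $K$, which lies in one of these cycles $K_i$. The side containing the loop has nonabelian image in the group of $K_i$. Since $K_i$ is prime, the arc is unknotted. So the marking is admissible.

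The knot $K$ determines the unordered pair $\{K_1,K_2\}$. Lemma \ref{lem:encode} therefore gives
\[
\#\Pk(n_1)\cdot\#\Pk(n_2)\le C(n_1+n_2)^C\,\#\Pk(n_1+n_2+C).
\]
Thus $\log\#\Pk(n-C)$ is superadditive up to a logarithmic error, and the limit exists by the de Bruijn--Erd\H{o}s form of Fekete's lemma \cite{BE}. Counting two-bridge knots gives $\lambda\ge2$ \cite{ES}, and counting planar maps gives $\lambda<\infty$ \cite{Tu}.
\end{proof}

The next proposition is our version of the insertion argument of \cite{CCT}.

\begin{prop}\label{prop:gain}
Let $\ell\ge1$ and $a,b,q,N=O(n)$. Let $\mathcal K$ be a set of prime knots $K$ with $q(K)\le q$. Suppose that each $K\in\mathcal K$ has a diagram with at most $n$ crossings, an admissible marking $S$ of cost at most $a$, a subdivision into at most $b$ arcs, and $N$ further disjoint nonabelian loops, called \emph{candidates}, such that:
\begin{enumerate}
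\item adding any $m$ candidates to $S$ raises the cost by at most $\ell m$;
\item candidates whose first vertices lie on the same arc have tuples in different $\Gamma_S$-orbits.
\end{enumerate}
Then
\[
\#\mathcal K\le\lambda^{n+o(n)}\exp\big(C(a+b+q)-e^{-C\ell}N\big).
\]
\end{prop}

\begin{proof}
Give $S$ one colour and the candidates the other. For $K\in\mathcal K$ and a set $I$ of $m$ candidates, consider the marked knot $(K,S\cup I)$. By Lemmas \ref{lem:encode} and \ref{lem:rate}, these have at most $\lambda^{n+o(n)}e^{C(a+q+\ell m)}$ homeomorphism types.

Fix a type. It determines $K$, and hence $S$. For each $I$ of this type, choose a homeomorphism to a fixed representative. Record the rotation it induces on the vertices of $S$, which are cyclically ordered by $K$. Record also how many members of $I$ have their first vertex on each arc, after cutting $K$ once more at a vertex of $S$. There are at most $a\,2^{m+b+1}$ records.

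If $I$ and $I'$ have the same record, then some $h\in\Gamma_S$ takes $I$ to $I'$. It preserves the linear order along $K$, so it takes the $i$th member of $I$ to the $i$th member of $I'$. These two members start on the same arc, so they coincide by (2). Thus $I=I'$, and
\[
\#\mathcal K\cdot\binom Nm\le\lambda^{n+o(n)}e^{C(a+b+q)}e^{C\ell m}.
\]
Now use $\binom Nm\ge(N/m)^m$ with $m=\lfloor e^{-C\ell-1}N\rfloor$.
\end{proof}

To verify condition (2), we need a cheap marking with few symmetries.

\begin{prop}\label{prop:frame}
Let $K$ be a prime knot with a diagram and a division with $k$ cut edges. There is an admissible marking $S$ of cost at most $C(k+1)$, crossing each edge of $\Theta$ at most $C$ times, such that every $h\in\Gamma_S$ has the following properties.
\begin{enumerate}
\item If a homomorphism $\pi\colon G\to\bar G$ has cyclic image on every local companion, then $\pi\circ h_*$ is conjugate to $\pi$.
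\item If a prime companion is not local, then $h_*$ fixes the conjugacy class of the meridian of each position below it.
\end{enumerate}
\end{prop}

\begin{proof}
Start with all frame circles as loops. Whenever a ball meets $K$ in an unknotted arc, has boundary disjoint from the loops, and contains some loops, erase those loops. When this process stops, add one nonabelian loop with three vertices near a crossing. The result is an admissible marking $S$.

\emph{A companion disjoint from $S$ is local.} Indeed, it can be pushed off each of the balls just used, in reverse order, because such a ball is a regular neighbourhood of an arc of $K$. It then misses all frame circles. The hemispheres bounded by these circles are discs in an irreducible graph exterior, so the companion can be isotoped off them as well. It then lies in a cell.

Let $X$ be the exterior of $K\cup S$. Its boundary consists of annuli around the edges and a union $\partial_0$ of four-holed spheres around the vertices. Take $Y_1,\dots,Y_t$ as in Lemma \ref{lem:outer}, and let $X_0$ be their complement in $X$. Let $\Pi$ be the union of the edge annuli and the tori $\partial Y_i$.

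We claim that $(X_0,\Pi)$ is a pared manifold. It is irreducible and atoroidal, so by the annulus theorem it suffices to exclude embedded essential annuli with boundary in $\Pi$. An annulus between edge annuli caps off to a sphere meeting the graph twice, so it is inessential by the proof of Lemma \ref{lem:encode}. An annulus from an edge annulus to $\partial Y_i$ would exhibit $Y_i$ as a local knot on that edge. An essential annulus with both ends on tori would make the atoroidal manifold $X_0$ Seifert fibred. This proves the claim.

By Thurston's hyperbolization theorem \cite{Mo}, $X_0$ has a geometrically finite structure with parabolic locus $\Pi$. Since $\partial_0$ is incompressible, these structures are parametrized by the Teichm\"uller space of $\partial_0$ \cite{Mar,CM}. After an isotopy, $h$ preserves $(X_0,\Pi)$ and is the identity on $\partial_0$. It is therefore homotopic to an isometry that fixes the conformal boundary, and so it acts on $\pi_1X_0$ by an inner automorphism. After conjugating, we may assume that $h_*$ is the identity on $\pi_1X_0$. In particular it preserves each subgroup $\pi_1Y_i$.

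If $\partial Y_i$ compresses in $E(K)$, then its meridian is trivial in $G$, and so $\pi_1Y_i$ has trivial image in $G$. Otherwise $Y_i$ is a local companion. In both cases, the map $\pi$ in (1) factors on $\pi_1Y_i$ through $H_1(Y_i)$, which is generated by a curve in $X_0$. Since $\pi_1X$ surjects onto $G$, this proves (1).

Let $E_0$ be $E(K)$ minus those $Y_i$ that are companions. Its group is the image of $\pi_1X_0$, so $h_*$ fixes it. Make the JSJ tori of $K$ disjoint from $\partial E_0$. The top piece of a nonlocal prime companion does not lie in any $Y_i$. Any torus $\partial Y_i$ inside this piece is parallel to one of its inner boundary tori. So the piece is isotopic into $E_0$, which proves (2).
\end{proof}

\section{Counting}

Let $\Y$ be a finite set of prime knots. We assume it is \emph{closed}: every prime knot whose group is a quotient of the group of a member of $\Y$ belongs to $\Y$.

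\begin{definition}\label{def:prep}
Fix $\beta,\varepsilon,\kappa>0$. A prime non-cable knot $K$ with $q(K)\le\beta n$ is \emph{prepared} if it has a diagram with at most $n$ crossings, a division with at most $\beta n$ cut edges, and at most $\varepsilon n$ \emph{flagged} positions, such that:
\begin{enumerate}[label=(P\arabic*)]
\item each flagged position has a hyperbolic summand that is not a companion of any member of $\Y$;
\item the meridian of each flagged position is conjugate to $x_{p_0}^{e_0}\cdots x_{p_k}^{e_k}$ for a path $p_0,\dots,p_k$ in $\Theta$, with $k\le\kappa$ and $e_i\in\{0,\pm1\}$;
\item every local prime companion lies in a summand of a flagged position, and this summand belongs to $\Y$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:gap}
There are $\beta,\gamma>0$, depending only on $P$, with the following property. For every $\Y$ and $\kappa$, and every sufficiently small $\varepsilon$, the number of prepared knots is at most $\lambda^{n+o(n)}e^{-\gamma n}$.
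\end{prop}

We prove this first, and then reduce Theorem \ref{thm:main} to it.

Fix one preparation for each prepared knot $K$. Let $\bar K$ be obtained by deleting from the flagged positions all summands that belong to $\Y$, and let $\pi\colon G\to\bar G$ be the quotient map. By (P1), a deleted summand contains no flagged position. Also by (P1), every flagged position survives in $\bar K$, where none of its summands belongs to $\Y$. The knot $\bar K$ is prime and non-cable. By (P3) and (C1), every local companion has cyclic image in $\bar G$. Until the end of the proof of Proposition \ref{prop:gap}, we write $x_p$ for the image in $\bar G$ of the Wirtinger generator, and call it the \emph{label} of $p$.

\subsection{Types}
A vertex of $\Theta$ is \emph{active} if some neighbour has a different label. Active vertices exist because $\bar G$ is not cyclic. The \emph{depth} of a vertex is its distance to the set of active vertices. Let $L_R$ be the number of vertices of depth $R$.

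Let $A$ be a large constant, to be chosen depending only on $P$. Since $\sum_R L_R\le2n$ and the harmonic series diverges, there is $R_1=R_1(A)$ such that
\begin{equation}\label{eq:level}
L_R\le A^{-3}n/R\qquad\text{for some }R\in\{1,\dots,R_1\}.
\end{equation}
We count separately for each value of $R$. Vertices of depth at most $R$ are \emph{shallow}, and the others are \emph{deep}. Put $r=\lceil e^{AR}\rceil$. Partition the vertices into connected \emph{regions} of at most $r$ vertices, with at most
\[
b=Ce^{-AR/2}n
\]
edges between different regions. These regions are unrelated to the division in Definition \ref{def:prep}.

For each shallow vertex $p$ we choose a neighbour $p^+$ and an element $z_p$. If $p$ is active, take $p^+$ with a different label and put $z_p=x_{p^+}$. Otherwise take $p^+$ of smaller depth and put $z_p=z_{p^+}$. Then $z_p\neq x_p$, and $z_p$ is the label of a vertex within distance $R+1$ of $p$. The pair $(x_p,z_p)$ has trivial centralizer in $\bar G$.

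We now define types.
\begin{itemize}
\item The type $\tau$ of a shallow vertex $p$ is its region together with the conjugacy class of $(x_p,z_p)$. Choose a representative $(\xi_\tau,\zeta_\tau)$ of this class. Let $g_p$ be the unique element with $(x_p,z_p)=g_p(\xi_\tau,\zeta_\tau)g_p^{-1}$.
\item The type $\tau$ of a deep vertex $p$ is its component in the subgraph spanned by the deep vertices of its region. Labels are constant on this component. Put $\xi_\tau=x_p$ and $g_p=1$.
\item The type of an oriented edge $pp'$ consists of the types of $p$ and $p'$ and the element $t_{pp'}=g_p^{-1}g_{p'}$.
\item The type of a face is the sequence of edge types around it, read from a chosen vertex, together with the crossing information if it is a crossing square.
\end{itemize}
We write $\xi_p$ and $\zeta_p$ for the elements attached to the type of $p$. For a path $p_0,p_1,\dots$ we put $u_i=t_{p_0p_1}\cdots t_{p_{i-1}p_i}$, so that $u_i\xi_{p_i}u_i^{-1}=g_{p_0}^{-1}x_{p_i}g_{p_0}$.

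Name each vertex type and edge type by its region and an integer at most $8r$, using the region of the initial vertex for an edge. Regard $\xi_\tau$, $\zeta_\tau$ and the $t$'s as symbols indexed by these names. The \emph{sketch} of $K$ consists of the adjacency graph of the regions, the symbols, the endpoint types of each edge type, and the following \emph{sets} of relations and words.
\begin{enumerate}[label=(S\arabic*)]
\item $t_{pp'}t_{p'p}=1$ for each edge, and $t_{pp'}=1$ if $p$ and $p'$ are deep vertices of the same type.
\item The product of the $t$'s around each face is $1$.
\item For each crossing square $p_0,\dots,p_3$, the Wirtinger relations hold among the four elements $u_i\xi_{p_i}u_i^{-1}$.
\item For each shallow $p$, we have $\zeta_p=t_{pp^+}\xi_{p^+}t_{pp^+}^{-1}$ if $p$ is active, and $\zeta_p=t_{pp^+}\zeta_{p^+}t_{pp^+}^{-1}$ otherwise.
\item For each flagged position, the word $\prod_iu_i\xi_{p_i}^{e_i}u_i^{-1}$ given by (P2).
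\end{enumerate}
The relations (S1)--(S4) hold in $\bar G$. A relation that occurs at many places is recorded only once, and the sketch does not record the diagram.

\begin{lem}\label{lem:sketch}
If two prepared knots $K$ and $K'$ have the same sketch, then $\bar K=\bar K'$.
\end{lem}

\begin{proof}
We use primes for the values in $\bar G'$ of the common symbols. Label each oriented edge $pp'$ of the complex $\Theta$ of $K$ by the value $t'_{pp'}$ of its symbol. By (S1) and (S2), this is a cocycle on $S^2$. So there are elements $\hat g_p\in\bar G'$ with $t'_{pp'}=\hat g_p^{-1}\hat g_{p'}$. By (S3), the elements $\hat g_p\xi'_p\hat g_p^{-1}$ satisfy the Wirtinger relations of $K$. They define a homomorphism $\psi\colon G\to\bar G'$.

By (S5), $\psi$ sends the meridian of each flagged position of $K$ to a conjugate of the meridian of a flagged position of $\bar K'$. That position has no summand in $\Y$, and $\Y$ is closed. By Lemma \ref{lem:kill}, $\psi$ has cyclic image on every deleted summand. Hence it induces $\psi\colon\bar G\to\bar G'$, with
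\[
\psi(x_p)=\hat g_p\xi'_p\hat g_p^{-1}.
\]
By (S4) and induction on depth, also $\psi(z_p)=\hat g_p\zeta'_p\hat g_p^{-1}$ for shallow $p$.

Put $k_p=\hat g_p^{-1}\psi(g_p)$. We claim that $k_p$ depends only on the type $\tau$ of $p$. If $p$ is shallow, then $k_p$ conjugates $(\psi(\xi_\tau),\psi(\zeta_\tau))$ to $(\xi'_\tau,\zeta'_\tau)$. The latter pair has trivial centralizer, which proves the claim in this case. If $p$ is deep, then $g_p=1$, and $\hat g_p$ is constant on the connected set $\tau$ by (S1). So we may write $k_\tau$. For each vertex type $\tau$, and each edge type from $\tau$ to $\sigma$ with symbol $t$, we obtain
\[
\xi'_\tau\in k_\tau\,\psi(\bar G)\,k_\tau^{-1},\qquad t'\in k_\tau\,\psi(\bar G)\,k_\sigma^{-1}.
\]

Now pass to the complex of $K'$, and fix a vertex $o$ of type $\tau_0$. For a vertex $p$ of type $\tau$, the element $(g'_o)^{-1}g'_p$ is a product of values $t'$ along a path. It therefore lies in $k_{\tau_0}\psi(\bar G)k_\tau^{-1}$. So every label $g'_p\xi'_\tau(g'_p)^{-1}$ lies in the conjugate of $\psi(\bar G)$ by $g'_ok_{\tau_0}$. These labels generate $\bar G'$, so $\psi$ is onto.

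By symmetry, $\bar G'$ also surjects onto $\bar G$. The groups are Hopfian, hence isomorphic. The prime knots $\bar K$ and $\bar K'$ therefore agree.
\end{proof}

\subsection{The growth gap}
Let $M$ be the number of face types of $K$. We distinguish two cases according to the size of $M$.

\begin{lem}\label{lem:poor}
If $A$ is large, and then $\varepsilon$ is small in terms of $A$, $\Y$ and $\kappa$, then for large $n$ at most $2^{n/2}$ prepared knots have $M\le A^{-2}n/R$.
\end{lem}

\begin{proof}
The graph of regions is connected and planar, with at most $b$ edges. There are at most $C^b$ such graphs up to isomorphism \cite{Tu}. Fix one. Its degrees are at most $8r$.

Apart from (S5), each item of the sketch involves boundedly many names, whose regions are at bounded distance from each other. So there are at most $nr^C$ possible items. Each item that occurs is determined by a face type and a bounded amount of further data, so at most $CM$ of them occur. The logarithm of the number of choices is at most
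\[
\frac{CA^{-2}n}{R}\log\big(r^CA^2R\big)\le\frac{Cn}{A}.
\]
In (S5) there are at most $\varepsilon n$ words, chosen among $nr^{C(\kappa+1)}$ possibilities.

By Lemma \ref{lem:sketch}, the sketch determines $\bar K$. To recover $K$, we specify the number of deleted summands of each oriented type in $\Y$ at each of the at most $Cn$ positions of $\bar K$. These numbers have sum at most $Cn$, and at most $4\varepsilon n\,\#\Y$ of them are nonzero.

The last two steps contribute a factor $e^{\eta n}$, where $\eta\to0$ as $\varepsilon\to0$. The total is at most $\exp(Cb+Cn/A+\eta n)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
By Lemma \ref{lem:poor} and $\lambda\ge2$, it remains to count the knots with $M>A^{-2}n/R$.

Call a face \emph{regular} if its vertices are shallow and its distance from every edge between regions exceeds $R+3$. At most $C8^Rb$ faces violate the distance condition. At most $8L_R$ faces have both shallow and deep vertices. Any other irregular face has all its vertices in one deep type, and each deep type gives boundedly many face types. There are at most $8L_R+2b$ deep types, since each is joined by an edge to a vertex of depth $R$ or to another region. By \eqref{eq:level}, for large $A$ the regular faces have at least
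\[
A^{-2}n/R-C(L_R+8^Rb)\ge A^{-2}n/(2R)
\]
different types.

For a regular face $f$, consider the elements $x_p$ and $z_p$ with $p\in f$. They are the labels of at most eight vertices, which lie in a subtree of $\Theta$ with $O(R)$ vertices inside the region of $f$. Let $\sigma_f$ be the corresponding loop. It is nonabelian, since $x_p$ and $z_p$ do not commute.

The elements $t_{pp'}$ do not change when all the pairs $(x_p,z_p)$, $p\in f$, are conjugated simultaneously. Hence the region of $f$ and the conjugacy class in $\bar G$ of the tuple of $\sigma_f$ determine the type of $f$ up to boundedly many choices. So we can greedily select
\[
N\ge A^{-2}e^{-CR}n
\]
regular faces, at mutual distances greater than $2R+10$, such that two selected faces in the same region have tuples that are not conjugate in $\bar G$. Their loops will be the candidates.

Let $S$ be the marking given by Proposition \ref{prop:frame} for the division in Definition \ref{def:prep}. By part (1) of that proposition, candidates in the same region have tuples in different $\Gamma_S$-orbits. Each candidate adds at most $CR$ to the cost. The knot changes region only at crossing squares that contain an edge between regions. So it can be cut into at most $Cb$ arcs, each staying in one region. By Proposition \ref{prop:gain}, the number of these knots is at most
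\[
\lambda^{n+o(n)}\exp\Big(\big(C\beta+Ce^{-AR/2}-A^{-2}e^{-CR}\big)n\Big).
\]
Choose $A$ so large that the second term in the exponent is at most a quarter of $A^{-2}e^{-CR}$ for all $R\ge1$. Then choose $\beta$ so small that the first term satisfies the same bound for all $R\le R_1$. Summing over $R\le R_1$ proves the proposition. The choices of $A$, $\beta$ and $\gamma$ do not involve $\Y$ or $\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Every knot contains arbitrarily many trivial tangles, so we may assume that $P$ is prime. Since $Q$ contains $P$, by Lemma \ref{lem:rate} it suffices to find $c>0$ with
\begin{equation}\label{eq:goal}
\#\{K\in\Pk(n):q(K)\le cn\}\le\lambda^{n+o(n)}e^{-cn}.
\end{equation}
Every prime knot has a nonabelian loop with three vertices and bounded cost. By Lemma \ref{lem:encode}, this gives a map to non-cable prime knots that raises $c(K)$ and $q(K)$ by at most $C$ and has fibres of size at most $Cn^3$. So it is enough to prove \eqref{eq:goal} for non-cable knots.

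\medskip\noindent\emph{Choice of constants.}
We use scales $s_0,\dots,s_\nu$ with $s_{j+1}\ge4s_j$. Divide a minimal diagram of $K$ at scale $s_\nu$, and then refine repeatedly. This gives nested divisions, of which the $j$th has cells of size at most $s_j$ and at most $Cn/\sqrt{s_j}$ cut edges. We speak of $j$-cells and $j$-local companions. A $j$-local companion is also $(j+1)$-local.

Let $\beta$ and $\gamma$ be as in Proposition \ref{prop:gap}. Choose $s_0$ so that the $0$th division has at most $\beta n/3$ cut edges. The $0$-local prime companions have bounded wrapping numbers, so by (C4) each has at most $d=d(s_0)$ ancestors. Choose $\nu$ so that $Cs_0d/\nu\le\beta/3$. Given $s_j$, make the following choices in order.
\begin{itemize}
\item Let $\Y_j$ be the smallest closed set containing the prime companions that fit in cells of size at most $s_j$. It is finite by \cite{AL}.
\item Let $J_j$ be a hyperbolic knot that is not a companion of any member of $\Y_j$.
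\item For each cell of size at most $s_j$ and each set of disjoint prime companions in it, add a summand $J_j$ to each of these companions. Fix a connected diagram of the modified cell. Only finitely many cells arise. Let $\kappa_j$ bound their sizes, and also the path lengths needed to write the meridians of these companions as in (P2), before and after the modification.
\item Choose $\varepsilon_j$ small enough for Proposition \ref{prop:gap}, with $\Y_j$ and $\kappa_j$, and for Case 2 below.
\item Choose $s_{j+1}$ large enough for Case 1 below.
\end{itemize}
The constant $c$ is chosen last. We discard the finitely many knots $K$ for which $E(K)$ is itself $\nu$-local.

\medskip\noindent\emph{Choice of a scale.}
Call a $0$-local prime companion \emph{$j$-exceptional} if one of its ancestors is $(j+1)$-local but not $j$-local. Each such companion is exceptional for at most $d$ values of $j$. So for some $j<\nu$ there are at most $Cdn/\nu$ exceptional companions. We count separately for each $j$.

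Flag a position if it has a $j$-local summand and lies below a prime companion that is not $(j+1)$-local. No flagged position lies inside a $j$-local prime companion. Moreover:
\begin{equation}\label{eq:cover}
\begin{gathered}
\text{every nonexceptional $0$-local prime companion}\\
\text{lies in a $j$-local summand of a flagged position.}
\end{gathered}
\end{equation}
Indeed, take the outermost $j$-local prime companion that contains it. Its parent is not $j$-local, and hence is not $(j+1)$-local.

\medskip\noindent\emph{Case 1: there are more than $\varepsilon_jn$ flagged positions.}
Let $S$ be the marking given by Proposition \ref{prop:frame} for the $(j+1)$st division. By part (2) of that proposition, $\Gamma_S$ fixes the conjugacy class of the meridian of every flagged position. By (C2), these classes are distinct.

For each $j$-cell that contains a summand of a flagged position, take a loop whose tuple lists all Wirtinger generators of the cell. This loop is nonabelian and adds at most $Cs_j$ to the cost. Every flagged meridian is a word of length at most $\kappa_j+1$ in one of these tuples. A given $\Gamma_S$-orbit of tuples therefore accounts for at most $w_j=(Cs_j)^{\kappa_j+1}$ flagged positions. So we have at least $\varepsilon_jn/w_j$ candidates in different orbits. By Proposition \ref{prop:gain}, the number of knots in this case is at most
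\[
\lambda^{n+o(n)}\exp\Big(\big(Cs_{j+1}^{-1/2}+Cc-e^{-Cs_j}\varepsilon_j/w_j\big)n\Big).
\]
The coefficient of $n$ is negative when $s_{j+1}$ is large and $c$ is small.

\medskip\noindent\emph{Case 2: there are at most $\varepsilon_jn$ flagged positions.}
For each flagged position, choose a $j$-local summand, and add a summand $J_j$ next to it inside its $j$-cell. Call the new summands \emph{placeholders}, and call the resulting knot $K^\sharp$. It is prime and non-cable by (C3). It has a diagram with at most $n'=(1+\kappa_j\varepsilon_j)n$ crossings, which agrees with that of $K$ outside the modified cells. Its flagged positions satisfy (P1) and (P2).

Divide this diagram as follows. Keep each $0$-cell that lies in an unmodified $j$-cell and contains no exceptional companion. Make every other crossing a cell of size one. For small $\varepsilon_j$, the number of cut edges is at most
\[
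\beta n/3+Cs_0dn/\nu+C\kappa_j\varepsilon_jn\le\beta n .
\]
A local prime companion of $K^\sharp$ lies in a kept $0$-cell. It contains no placeholder, so by (C3) it is also a companion of $K$, where it is $0$-local and nonexceptional. By \eqref{eq:cover}, it lies in a $j$-local summand of a flagged position. That summand is unchanged in $K^\sharp$ and belongs to $\Y_j$. This proves (P3).

We next bound $q(K^\sharp)$, which we may assume to be at least $3$. The placeholders are characteristic pieces, so each ball in $\mathcal B(K^\sharp)$ either contains a placeholder or misses all of them. We recover $K$ by replacing the placeholders with solid tori, and a ball that misses them is then a copy of $Q$ in $K$. Hence
\[
q(K^\sharp)\le q(K)+\varepsilon_jn+2\le\beta n
\]
for small $c$ and $\varepsilon_j$ and large $n$.

Thus $K^\sharp$ is prepared, with $n'$ in place of $n$. It determines $K$ once we choose the placeholders among its at most $Cn'$ prime companions. By Proposition \ref{prop:gap}, the number of knots in this case is at most
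\[
\lambda^{n'+o(n)}e^{-\gamma n'}\sum_{i\le\varepsilon_jn}\binom{\lceil Cn'\rceil}{i}\le\lambda^{n+o(n)}e^{-\gamma n/2},
\]
provided that $\varepsilon_j$ is small.

Summing the two cases over $j<\nu$, and decreasing $c$, gives \eqref{eq:goal}. \qed

\section{Invariants}\label{sec:inv}

For a nontrivial knot $J$, let $P(J)$ be the sum of two copies of $T(J)$. Position the second copy so that it joins the end of one string of the first copy to the beginning of the other. Then $P(J)$ is a prime tangle, and one of its strings runs through a $J$-knotted tube twice in the same direction.

\begin{proof}[Proof of Corollary \ref{cor:BM}]
Apply Theorem \ref{thm:main} to $P(J)$. Each copy of $P(J)$ in $K$ contains an exterior of $J$ whose meridian has linking number $\pm2$ with $K$. Its boundary is therefore incompressible and not parallel to $\partial E(K)$. Disjoint copies give disjoint companions.
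\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
The linear upper bounds are classical. For the lower bounds, let $J$ be the figure-eight knot. By the preceding proof, all but exponentially few $K\in\Pk(n)$ have $k\ge cn$ companions of type $J$ and winding number $2$, lying in disjoint copies of $P(J)$.

Simplicial volume is additive along incompressible tori \cite{So}. So the simplicial volume of $K$ is at least $k$ times that of $J$.

The Alexander module of a satellite with winding number $w$ is the direct sum of the module of the pattern knot and the module of the companion with $t$ replaced by $t^w$ \cite{LM}. Removing the $k$ companions one at a time, we see that the Alexander module of $K$ has the direct summand
\[
\big(\Z[t^{\pm1}]/(t^4-3t^2+1)\big)^k .
\]
It therefore needs at least $k$ generators. The number of generators is at most twice the genus, at most the unknotting number \cite{Na}, and at most $\operatorname{rank}G-1$. Finally, $\operatorname{rank}G-1$ is at most the tunnel number, which is less than the bridge number, which is at most the braid index.
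\end{proof}

\end{document}
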